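\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\hyp}{\mathbb H}
\newcommand{\Euc}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Cone-manifold structures with prescribed holonomy\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed oriented manifold of dimension $n\geq 3$. A hyperbolic cone-manifold structure on $M$ whose cone angles are multiples of $2\pi$ has a holonomy representation of positive volume. We prove the converse for every representation with non-discrete image. This is the analogue, in all higher dimensions, of a conjecture of Goldman about surfaces. It remains true, for branched structures, when $\hyp^n$ is replaced by any contractible homogeneous Riemannian manifold.

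In dimension three we treat discrete representations too. A representation of positive volume can fail to be a holonomy only if its image is a lattice and its volume is once or twice the covolume, and both exceptions occur. The proofs cancel the negatively oriented part of an equivariant map at the cost of adding handles to $M$, and then remove the handles by surgery on the branch set.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and results}

Which representations of a fundamental group come from geometric structures? Without singularities, very few do: a hyperbolic structure on a closed manifold is complete, so its holonomy is discrete and faithful. Mathews \cite{M1} poses the question for an arbitrary geometry with cone singularities allowed, and answers it for hyperbolic punctured tori. For the holonomy to be defined on $\pi_1(M)$, the cone angles must be multiples of $2\pi$, so that the developing map is a branched covering. We take up the question for closed manifolds of dimension at least three.

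By a \emph{geometry} we mean a contractible oriented Riemannian manifold $X$ with transitive isometry group. Examples are $\hyp^n$, $\Euc^n$, all symmetric spaces of non-compact type, and the six aspherical geometries of Thurston. A \emph{branched $X$-structure} on $M$ is a triangulation together with an equivariant developing map which embeds each $n$-simplex in $X$, preserving orientation. For $X=\hyp^n$ or $\Euc^n$ the simplices are required to be geodesic, and this is the same as a cone-manifold structure with all cone angles multiples of $2\pi$. Precise definitions are in section \ref{sec:prelim}.

There is one evident obstruction. A representation $\rho$ has a \emph{volume} $\Vol(\rho)$, the integral over $M$ of the volume form of $X$ pulled back by any equivariant map. For a holonomy this is the total volume of the simplices, so it is positive. Our main result is that for non-discrete representations there is no other obstruction.

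\begin{thm}\label{thm:main}
Let $X$ be a geometry of dimension $n\geq 3$, let $M$ be a closed connected oriented PL $n$-manifold, and let $\rho:\pi_1(M)\To\Isom^+X$ have non-discrete image. The following are equivalent:
\begin{enumerate}[(i)]
\item $\rho$ is the holonomy of a branched $X$-structure on $M$;
\item $\Vol(\rho)>0$.
\end{enumerate}
\end{thm}

In dimension three we can include discrete representations and simplify the singular locus.

\begin{thm}\label{thm:three}
Let $X$ be a geometry of dimension $3$, let $M$ be a closed connected oriented $3$-manifold, and let $\rho:\pi_1(M)\To\Isom^+X$ have positive volume and image $\Gamma$. Then $\rho$ is the holonomy of a branched $X$-structure on $M$, except possibly when $\Gamma$ is discrete and
\[
\Vol(\rho)=\vol(X/\Gamma)\quad\text{or}\quad \Vol(\rho)=2\vol(X/\Gamma).
\]
The singular locus may be taken to be a link, with cone angle $4\pi$.
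\end{thm}

Both exceptions occur (section \ref{sec:exceptions}). In the hyperbolic case the link is a union of disjoint closed geodesic polygons.

We note two special cases. First, if $M$ is a closed hyperbolic $3$-manifold, then every non-discrete Galois conjugate of its holonomy which has positive volume is the holonomy of a hyperbolic cone-manifold structure on $M$. Second, let $\omega_1,\dots,\omega_n\in H^1(M;\R)$ have a non-discrete group of periods in $\R^n$. Then they are the periods of a branched translation structure if and only if $\langle\omega_1\cup\dots\cup\omega_n,[M]\rangle>0$.

The earlier results closest to ours are the following.

\begin{itemize}
\item \textbf{Hyperbolic surfaces.} Tan \cite{Tan} found discrete representations of positive volume which are not holonomies. Goldman \cite[conj.~3.9]{Goldman} conjectured that every dense representation of positive volume is one. After partial results of Mathews \cite{M2} and Faraco \cite{Faraco}, Deroin and Tholozan \cite{DT} settled the case of one simple branch point. They also formulate a strong version of the conjecture, in which the only exceptions are discrete and satisfy $\Vol(\rho)=\vol(\hyp^2/\Gamma)$. Theorems \ref{thm:main} and \ref{thm:three} are the higher-dimensional counterparts of these two statements.

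\item \textbf{Translation and projective surfaces.} Haupt \cite{Haupt} determined the periods of translation surfaces. Gallo, Kapovich and Marden \cite{GKM} showed that every non-elementary representation into $PSL_2\C$ comes from a projective structure with at most one branch point.

\item \textbf{Three-manifolds with boundary.} Leleu \cite{Leleu} realised every liftable representation in constant curvature when the boundary is non-empty and no condition is imposed on it; see \cite[sec.~1.1]{M1}. There is no volume obstruction in that setting.

\item \textbf{Branched coverings of three-manifolds.} Edmonds \cite{Edmonds} proved that a $\pi_1$-surjective map of degree at least $3$ between closed oriented $3$-manifolds is homotopic to a branched covering. This is the case of theorem \ref{thm:three} in which $\Gamma$ is discrete and torsion-free. We do not use it.
\end{itemize}

When $\Gamma$ is not discrete there is no quotient manifold to cover. The developing map has infinite degree, and its branch values may be dense in $X$. We adapt several classical devices to this situation: Hopf's cancellation of sheets of opposite sign \cite{Hopf}, Thurston's jiggling of triangulations \cite{Thurston}, and Montesinos's realisation of surgery by a change of branch set \cite{Montesinos}. Pairs of paths with the same developed image, called twins, are a standard tool for moving branch points on surfaces \cite{CDF}.

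Our arguments need arcs in general position to be disjoint, so they say nothing about surfaces. Nor do we treat discrete representations when $n\geq4$.

\subsection{Structure of this paper}

Section \ref{sec:prelim} contains definitions and some local operations on developing maps.

In section \ref{sec:geometry} we study a given branched structure. We show that surgery on any loop with trivial holonomy can be carried out within the class of branched structures. In particular, superfluous $1$-handles can be removed.

In section \ref{sec:measures} we consider a non-discrete representation. Haar measure on the closure of its image provides a substitute for the degree. We use it to fit the negative part of an equivariant map, piece by piece, inside the positive part.

Section \ref{sec:construction} proves the two theorems, and section \ref{sec:exceptions} gives the exceptional examples.

\section{Preliminaries}\label{sec:prelim}

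Throughout, $X$ is a geometry of dimension $n\geq3$, and $M$ is a closed connected oriented PL $n$-manifold. The metric of $X$ is complete and real analytic, and $\Isom X$ is a Lie group acting properly and analytically.

\subsection{Volume and degree}

Let $\rho:\pi_1(M)\To\Isom^+X$ have image $\Gamma$. Write $\tilde M$ for the universal cover and $\hat M=\tilde M/\ker\rho$, so that $\Gamma$ acts freely and properly discontinuously on $\hat M$ with quotient $M$. As $X$ is contractible, equivariant maps $f:\hat M\To X$ exist and are unique up to equivariant homotopy. For piecewise smooth $f$ put
\[
\Vol(\rho)=\int_M f^*\vol_X .
\]
We call $(M,\rho)$ and $(M',\rho')$ \emph{bordant over $\Gamma$} if both representations extend to a single homomorphism $\pi_1(W)\To\Gamma$, where $W$ is a connected oriented cobordism between $M$ and $M'$. By Stokes' theorem the volume is independent of $f$ and invariant under bordism.

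Suppose $\Vol(\rho)>0$. If $\Gamma$ is discrete, then $f$ is proper, $X/\Gamma$ is compact, and $f$ has degree $\Vol(\rho)/\vol(X/\Gamma)$. We call this integer $\deg\rho$. If $\Gamma$ is not discrete we put $\deg\rho=\infty$.

\subsection{Branched structures and cone-manifolds}

If $X$ is $\hyp^n$ or $\Euc^n$, a compact set is \emph{tame} if it is a finite union of geodesic simplices. A map is tame if it is continuous and piecewise projective, using the Klein model for $\hyp^n$. For the other geometries, tame means subanalytic.

Tame sets and maps are subanalytic in both cases. Finitely many compact subanalytic sets can be triangulated simultaneously, and the resulting PL structure is unique up to isotopy \cite{SY}. So a space glued from tame pieces by tame maps has a well-defined PL type. We use regular neighbourhoods, general position and handle theory \cite{RS} freely, always in a tame triangulation of the sets at hand. The results are again tame.

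\begin{defn}
A \emph{folded structure} on $M$ with holonomy $\rho$ is a continuous equivariant map $\D:\hat M\To X$ which, for some triangulation of $M$, is a tame embedding on each lifted $n$-simplex. A simplex is \emph{positive} or \emph{negative} according as $\D$ preserves or reverses its orientation. A \emph{branched structure} is a folded structure with no negative simplices.
\end{defn}

We also write $\D$ for the lift to $\tilde M$. If $X$ is $\hyp^n$ or $\Euc^n$, a branched structure presents $M$ as a union of geodesic simplices glued by isometries, with total angle a multiple of $2\pi$ about each $(n-2)$-simplex. Conversely, the holonomy of such a cone-manifold structure kills the meridians of the $(n-2)$-simplices, so its developing map is a branched structure.

The \emph{branch set} $B\subset M$ of a branched structure consists of the points where $\D$ is not a local homeomorphism. It lies in the $(n-2)$-skeleton. A branch point is \emph{standard of index $k$} if near it $\D$ is equivalent to the PL version of the map
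\[
\C\times\R^{n-2}\To\C\times\R^{n-2},\qquad (z,x)\mapsto(z^k,x).
\]
Triangulating $\D$ locally shows that all branch points are standard outside a closed tame set $B_0$ of dimension at most $n-3$. The set $B\setminus B_0$ has finitely many components.

\subsection{Local operations}\label{sec:local}

\textbf{Cancelling.} Let $f:\hat M\To X$ be equivariant. Let $Q,Q'\subset M$ be disjoint $n$-balls with lifts which $f$ maps homeomorphically onto the same ball in $X$, one reversing and one preserving orientation. Delete their interiors and glue their boundaries as $f$ prescribes. This attaches a $1$-handle, and gives $M'\cong M\#(S^1\times S^{n-1})$. Performing the operation equivariantly in $\hat M$, we obtain an equivariant map for a representation of $\pi_1(M')$ which extends $\rho$ and has the same image.

\medskip\noindent
\textbf{Splitting.} Let $\tau$ be an $(n-2)$-simplex, in a fine triangulation of the branch set, whose interior is standard of index $k$. On a suitable neighbourhood of its interior, $\D$ is a join $\tilde D*\partial\tau\To D*\partial\tau$, where $\tilde D\To D$ is a $k$-fold cyclic covering of discs. Replace the covering of discs by one with the same boundary values and with $k-1$ branch points of index $2$, having distinct images in general position. The manifold and the holonomy are unchanged. The ball $\tilde D*\partial\tau$ now covers its image with monodromy the full symmetric group.

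\medskip\noindent
\textbf{Resolving.} Let $n=3$. Suppose tetrahedra are glued in pairs along their faces and developed positively into $X$. The resulting space is a manifold except perhaps at the vertices. After splitting along every branched edge, the map near a vertex is the cone on a simple branched covering $F\To S^2$, where $F$ is a closed connected surface.

By the theorem of L\"uroth and Clebsch (see \cite{BE}), such a covering is equivalent to one whose branch values come in consecutive pairs with equal transpositions. It therefore extends over the $3$-ball, branched along trivial arcs joining the pairs, with total space a handlebody. Replace each cone by this extension. The result is a manifold, and its branch set is a link of index $2$. If the space was already a manifold, each handlebody is a ball, and neither the manifold nor the holonomy changes.

\section{The geometry of branched structures}\label{sec:geometry}

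In this section $\D$ is a branched structure on $M$ with holonomy $\rho$, and $\deg\rho\geq3$.

\subsection{Clean points and path lifting}

Call a point of $X$ \emph{generic} if it has trivial stabiliser in $\Gamma$ and is not the image of a branch point. A non-trivial orientation-preserving isometry has fixed set of codimension at least $2$. So the non-generic points form a countable union of tame sets of codimension at least $2$, and any path can be approximated by a tame path whose interior is generic.

Call a branch point of $\hat M$ \emph{clean} if it is standard of index $2$ and no other branch point of $\hat M$ has the same image. We use the same word for the corresponding points of $M$ and $\tilde M$.

Split $\D$ along one small simplex in each component of $B\setminus B_0$. Call the resulting balls, and their lifts, \emph{patches}.

\begin{lem}\label{lem:clean}
After a small isotopy of the branch values inside the patches, every patch contains two clean points.
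\end{lem}

\begin{proof}
In each patch of $M$ choose two small disjoint standard neighbourhoods of index $2$. Lift them to $\hat M$, and use target coordinates $(z,x)$ in which the branch values are $\{z=0\}$. In each chart triangulate the $x$-plane, and fix a small $(n-2)$-simplex $\Delta$ and a generic point $u=(z_0,x_0)$, with $z_0$ small and $x_0$ interior to $\Delta$. Choose these points in distinct $\Gamma$-orbits, and let $E$ be the countable union of their orbits.

On each neighbourhood compose $\D$ with a compactly supported homeomorphism carrying $\{z=0\}$ to the graph $\{z=\psi(x)\}$. Here $\psi$ is small, affine on each simplex, zero at all vertices outside $\Delta$, and satisfies $\psi(x_0)=z_0$.

Let $(z',x')\neq u$ be a point of $E$ in the chart; then $z'\neq0$. If $x'=x_0$, or if all such $\psi$ vanish at $x'$, the graph misses this point. Otherwise $\psi(x')$ and $\psi(x_0)$ are independent linear functions of the values of $\psi$ at the vertices of $\Delta$, and almost every admissible graph misses it. So we can arrange that each graph meets $E$ only in its own point $u$. The branch point over $u$ is then clean.
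\end{proof}

We assume from now on that this has been done.

The map $\D$ is locally finite-to-one and $M$ is compact. Hence there is $\delta>0$ such that any connected subset of $\tilde M$ whose image has diameter less than $\delta$ lies in the star of a vertex. So the lifts of a path from a given point remain in a compact set, which can be chosen to serve for all nearby paths as well.

In particular a generic path lifts uniquely from any point over its origin. The same holds if only its last point is non-generic, since the fibres are discrete. Thus all generic fibres in $\hat M$ have the same cardinality. This cardinality is $\deg\rho$. For discrete $\Gamma$ that is clear. Otherwise, a point interior to the image of a simplex lies in infinitely many translates of that image.

We shall often use the following form of general position. Suppose finitely many arcs in $X$ are given, with finitely many lifts to $\hat M$. Only finitely many elements of $\Gamma$ can identify points on or near these lifts. Distinct points of $\hat M$ over the same generic point have distinct images in $M$. Since $n\geq3$, short arcs in $X$ can be pushed off one another. So after a small perturbation of the arcs, their lifts have no accidental intersections in $M$.

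\subsection{Twins}

Fix a generic point $w$, and let $F$ be its fibre in $\tilde M$. The \emph{colour} of $y\in F$ is its image in $\hat M$. There are at least three colours.

\begin{defn}
Distinct points $y,y'\in F$ are \emph{twins}, written $y\sim y'$, if some path $a$ starting at $w$ has lifts from $y$ and $y'$ which avoid the branch set until they end at the same clean point of a patch.
\end{defn}

After a perturbation, $a$ is generic except at its end. Twins have different colours, since otherwise a non-trivial deck transformation would carry one lift to the other and fix their common endpoint.

The monodromy of a patch is $2$-transitive. So $y\sim y'$ as soon as the two lifts of some path avoid the branch set and end in the same patch, and we may then make them end at either of its two chosen clean points.

\begin{lem}\label{lem:chain}
Any two points of $F$ are joined by a finite chain of twins.
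\end{lem}

\begin{proof}
First suppose that distinct lifts of a path from $w$ avoid the branch set until they reach a common standard branch point $q$ outside the patches. Stop just short of $q$, and continue alongside the component of the original $B\setminus B_0$ which contains $q$. We pass through a chain of standard neighbourhoods, keeping two points with equal image, until both enter a patch. So the initial points are twins.

Now let $y,y'\in F$ be joined by a path $c$ which avoids the branch set. As $X$ is simply connected, there is a map $A:[0,1]^2\To X$ with $A(t,0)=\D(c(t))$ which sends the other three sides to $w$. All lifts of the paths $A(t,\cdot)$ from $c(t)$ lie in one compact tame set, even after a small perturbation of $c$ and $A$. Let $P$ be the image of the branch points in this set. By general position we may assume that $A^{-1}(P)$ is a finite subset of the open square, with distinct first coordinates, and that $A$ misses the images of the non-standard points among them.

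For all but finitely many $t$, the path $A(t,\cdot)$ therefore has a unique lift from $c(t)$. Its endpoint $e(t)\in F$ is locally constant, with $e(0)=y$ and $e(1)=y'$. It can jump at $t_0$ only if the lift at $t_0$ runs into a standard branch point $q$. The values of $e$ on the two sides of $t_0$ are then the endpoints of two lifts, starting at $q$, of the rest of $A(t_0,\cdot)$. Reversing these lifts shows that the two values are twins, whether $q$ lies in a patch or not.
\end{proof}

\begin{lem}\label{lem:lasso}
Let $y\sim y'$, and let $y''\in F$ have a colour different from both. Then there is a generic loop at $w$ whose lift from $y$ ends at $y'$, and whose lift from $y''$ bounds an arbitrarily thin disc along an arc.
\end{lem}

\begin{proof}
Let $a$ exhibit $y\sim y'$, with lifts ending at the clean point $p$. In $\hat M$ only two lifts of $a$ end at $p$, and $p$ is the only branch point over $\D(p)$. So the lift of $a$ from $y''$ avoids the branch set altogether. Take the loop which follows $a$ almost to its end, goes once around the local branch values at $\D(p)$, and returns alongside $a$.
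\end{proof}

\begin{prop}\label{prop:twins}
Any two points of $F$ of different colours are twins.
\end{prop}

\begin{proof}
The twin relation has the following property:
\begin{equation}\label{eq:rainbow}
\text{if $y\sim y'\sim y''$ have three different colours, then $y\sim y''$.}
\end{equation}
Indeed the loop of lemma \ref{lem:lasso} carries the pair $(y,y'')$ to the pair $(y',y'')$.

Regard $F$ as a graph whose edges join twins. It is connected by lemma \ref{lem:chain}. Let $y,y'$ have different colours. By \eqref{eq:rainbow}, a shortest path between them alternates between those two colours. Let $Z$ be the largest connected subgraph which contains this path and uses only those colours. Some vertex $z$ of a third colour is adjacent to $Z$. Applying \eqref{eq:rainbow} along the edges of $Z$, we see that $z$ is adjacent to every vertex of $Z$. Hence $y\sim z\sim y'$, and \eqref{eq:rainbow} gives $y\sim y'$.
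\end{proof}

\subsection{Twin loops}

\begin{defn}
Let $a$ be an embedded tame arc in $X$ with generic interior. Suppose it has two distinct lifts $\alpha,\beta$ to $\hat M$ which start at one clean point and end at another. If the circle $\alpha\cup\beta$ embeds in $M$, its image is a \emph{twin loop}.
\end{defn}

A twin loop lifts to $\hat M$, so it has trivial holonomy. This is the only restriction.

\begin{prop}\label{prop:loops}
Every embedded PL loop in $M$ with trivial holonomy is ambient isotopic to a twin loop.
\end{prop}

\begin{proof}
Let the loop represent $g\in\ker\rho$. Choose $y,z\in F$ of different colours. The point $gy$ has the same colour as $y$, so $y\sim z$ and $z\sim gy$. Let $a_0,a_1$ exhibit these relations, with lifts ending at clean points $p_0,p_1$ which are distinct in $M$. The path
\[
y\To p_0\To z\To p_1\To gy
\]
in $\tilde M$ projects to a loop representing $g$. Its image in $\hat M$ consists of two lifts of $a=a_0^{-1}a_1$. Putting $a$ in general position gives a twin loop in the required free homotopy class.

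If $n\geq4$, homotopic embedded loops are ambient isotopic, and we are done. If $n=3$, they differ by isotopies and crossing changes. So let $K$ be a twin loop, given by $a,\alpha,\beta$, and let $K_1$ differ from $K$ by one crossing change. It suffices to show that $K_1$ is isotopic to a twin loop.

Up to isotopy, $K_1$ is the band sum of $K$ with a small meridian of $K$. The band follows an arc $b$ with both ends on $K$. Slide the ends along $K$ so that a lift of $b$ to $\hat M$ runs from $\alpha(s)$ to $\gamma\alpha(t)$, where $s\neq t$ are interior parameters and $\gamma\in\Gamma$. We may assume $\D\circ b$ is generic. Let $b'$ be its lift starting at $\beta(s)$.

The arc $b'$ does not end at $\gamma\alpha(t)$, and we claim that we may assume it does not end at $\gamma\beta(t)$. Suppose it does. Take corresponding interior points of $b$ and $b'$, and a third point in the same fibre of $\hat M$. By proposition \ref{prop:twins} and lemma \ref{lem:lasso}, we can insert a loop into $\D\circ b$ which diverts $b'$ to this third point, while $b$ merely acquires a thin finger. In general position the finger is embedded and misses $K$ and the rest of $b$. So $b$ changes by an isotopy, and the end of $b'$ changes. This proves the claim.

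By general position, $b$ and $b'$ now project to disjoint embedded arcs in $M$, and $b'$ meets $K$ only at its initial point. Modify $a$ near $a(s)$ by a detour along the developed image of the band and the meridian, both taken very thin. The effect on $\alpha$ is the prescribed band sum. The effect on $\beta$ is a band sum along $b'$ with a circle bounding a small disc disjoint from $K$, and this is an isotopy. The new twin loop is thus isotopic to $K_1$.
\end{proof}

\subsection{Surgery}

If $K\subset M$ is a framed loop with trivial holonomy, then $\rho$ extends uniquely over the trace of the surgery on $K$. It induces a representation $\rho^*$ of the fundamental group of the surgered manifold $M^*$, with the same image and volume as $\rho$.

\begin{prop}\label{prop:surgery}
Let $\rho$ be the holonomy of a branched structure on $M$, with $\deg\rho\geq3$. Let $K$ be an embedded PL loop with trivial holonomy. Then for some framing of $K$, and for every framing if $n=3$, the representation $\rho^*$ is the holonomy of a branched structure on $M^*$.
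\end{prop}

\begin{proof}
By proposition \ref{prop:loops} we may assume $K$ is a twin loop over an arc $a$. A thin regular neighbourhood $T$ of $a$ is an $n$-ball. It consists of a ball about each end of $a$, containing an unknotted $(n-2)$-disc of branch values, and a $1$-handle joining them. A neighbourhood $N$ of $K$ is mapped by $\D$ onto $T$ as the double cover branched over the two discs.

Let $\iota$ be the involution of $D^2\times D^{n-1}$ which is a reflection in each factor. The description of $T$ identifies the covering $N\To T$ with the quotient of $S^1\times D^{n-1}$ by $\iota$. When $n=3$ the identification can be chosen to induce any framing. Indeed $\iota$ is then $(z,z')\mapsto(\bar z,\bar z')$, which commutes with the twists $(z,z')\mapsto(z,z^kz')$ of $S^1\times D^2$.

Since $\iota$ is a half-turn about a subspace of codimension $2$, the quotient of
\[
\partial(D^2\times D^{n-1})=(S^1\times D^{n-1})\cup(D^2\times S^{n-2})
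\]
is a PL $n$-sphere $T\cup T'$. The closed complement $T'$ of the PL ball $T$ is a PL ball, by Newman's theorem \cite[ch.~3]{RS}. Choose a PL homeomorphism $T'\To T$ which is the identity on the common boundary.

Replace $N$ by $D^2\times S^{n-2}$, develop the new piece by
\[
D^2\times S^{n-2}\To T'\To T,
\]
and extend equivariantly. This is again a double branched cover of $T$, with the same boundary values as before. So we obtain a branched structure on $M^*$. Its holonomy agrees with $\rho$ on the complement of $N$, whose fundamental group surjects onto $\pi_1(M^*)$. Hence the holonomy is $\rho^*$.
\end{proof}

\begin{cor}\label{cor:handles}
Let $\rho$ be a representation of $\pi_1(M)$ with positive volume and $\deg\rho\geq3$. Let $\rho'$ be an extension of $\rho$ to $M'=M\#(S^1\times S^{n-1})$ with the same image. If $\rho'$ is the holonomy of a branched structure, then so is $\rho$.
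\end{cor}

\begin{proof}
Since the images agree, there is an embedded loop $K\subset M'$ with trivial holonomy which crosses the sphere $\{*\}\times S^{n-1}$ exactly once. A $2$-handle attached along $K$, with any framing, cancels the $1$-handle leading from $M$ to $M'$. The two handles form a product cobordism over which $\rho$ extends, and this identifies the surgered pair with $(M,\rho)$. Apply proposition \ref{prop:surgery}.
\end{proof}

\section{Representations with non-discrete image}\label{sec:measures}

In this section $\Vol(\rho)>0$ and $\Gamma$ is not discrete. Let $H$ be the closure of $\Gamma$. It is a Lie group of positive dimension, with identity component $H^0$ and Lie algebra $\mathfrak h$. We regard elements of $\mathfrak h$ as vector fields on $X$.

\subsection{Measures on orbits}

Let $\mu$ be a left Haar measure on $H$. For $w\in X$ and a Borel set $A\subset X$ put
\[
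m_w(A)=\mu\{h\in H: hw\in A\}.
\]
This is an $H$-invariant measure on $X$, finite on compact sets because the action is proper. By Fatou's lemma, $m_w(A)$ is lower semicontinuous in $w$ for open $A$, and upper semicontinuous for compact $A$. Call $A$ \emph{negligible} if $m_w(A)=0$ for every $w$.

\begin{lem}\label{lem:measure}\
\begin{enumerate}[(i)]
\item At every point of $X$, some element of $\mathfrak h$ is non-zero.
\item The measure $m_w(\bar B(w,r))$ tends to $0$ with $r$, uniformly for $w$ in a compact set.
\item A smooth hypersurface transverse to some $\xi\in\mathfrak h$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Otherwise the fixed set $Y$ of $H^0$ is non-empty. It is $\Gamma$-invariant, since $H^0$ is normal in $H$. It is also a contractible submanifold of dimension less than $n$. This is clear for $\hyp^n$ and $\Euc^n$. In general, contractibility of $X$ implies that a point stabiliser in $\Isom X$ is a maximal compact subgroup. Its action on $X$ is therefore smoothly conjugate to a linear one \cite[XV.3.1]{Hochschild}, and $Y$ becomes a proper linear subspace. So there is an equivariant map with values in $Y$, and $\Vol(\rho)=0$, a contradiction.

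(ii) As $r\to0$, the compact sets $\{h:d(hw,w)\leq r\}$ decrease to the stabiliser of $w$, which is $\mu$-null by (i). Their measures are upper semicontinuous in $w$, so Dini's theorem applies.

(iii) For each $h$, the curve $t\mapsto\exp(t\xi)hw$ meets the hypersurface at countably many times. Apply Fubini's theorem and the left invariance of $\mu$.
\end{proof}

\subsection{A folded structure}

The next lemma is a jiggling argument in the manner of \cite{Thurston}. Put $C_n=(32\sqrt n+2)^n$.

\begin{lem}\label{lem:jiggle}
There is a compact set $Z\subset X$ with the following property. For every small $\epsilon>0$ there is a folded structure with holonomy $\rho$, smooth on each simplex, in which each $n$-simplex $\sigma$ has a lift whose image $X_\sigma$ lies in $Z$ and has diameter at most $8\epsilon$. Moreover, for every $r>0$, each $X_\sigma$ can be cut into finitely many tame $n$-balls, called \emph{cells}, such that:
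\begin{enumerate}[(i)]
\item each cell has diameter at most $r/2$ and negligible boundary;
\item each point of $X$ is within distance $r$ of at most $C_n$ cells of $X_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix an equivariant map $f$, and let $Z$ be a compact neighbourhood of the image of a compact fundamental domain. The edgewise subdivisions of a triangulation of $M$ are arbitrarily fine, and the number of simplices at a vertex is bounded in all of them by one constant $D$. Choose one in which the $f$-images of simplices have diameter less than $\epsilon$.

Lift each $n$-simplex $\sigma$ to the fundamental domain, and take normal coordinates centred at the $f$-image of one of its vertices. By lemma \ref{lem:measure}(i) and compactness of $Z$, we can choose $\xi_\sigma\in\mathfrak h$, of bounded norm, whose value $u_\sigma$ at the centre is a unit vector.

We place the vertices of $M$ one at a time, equivariantly, putting each vertex $v$ within $\epsilon$ of $f(v)$. For every $\sigma$ containing $v$, we require the new point to be at distance at least $\theta\epsilon$, in the coordinates of $\sigma$, from the following proper affine subspaces:
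\begin{itemize}
\item the span of the vertices of $\sigma$ already placed;
\item the span of any non-empty set of at most $n-1$ of them, extended in the direction $u_\sigma$.
\end{itemize}
There are at most $2^nD$ subspaces in all, and each excludes a volume $O(\theta\epsilon^n)$. So the choice is possible for some $\theta>0$ depending only on $n$ and $D$.

In the coordinates of $\sigma$, its vertices span a Euclidean simplex $\Delta_\sigma$. It has diameter at most $4\epsilon$ and volume at least $(\theta\epsilon)^n/n!$. The angles between $u_\sigma$ and its facets are bounded below independently of $\epsilon$.

Extend over each simplex by projective interpolation if $X$ is $\hyp^n$ or $\Euc^n$, and by the Riemannian centre of mass \cite{Karcher} otherwise. Both constructions are analytic, commute with isometries and are compatible with faces. Rescaled by $1/\epsilon$, the metric in normal coordinates converges smoothly to the Euclidean metric, and both constructions converge in $C^1$ to affine interpolation, uniformly in the vertices. So for small $\epsilon$ they give an embedding $\phi:\Delta_\sigma\To X$ whose derivative is as close to the identity as we please. In particular $\phi$ is $2$-bi-Lipschitz. Put $X_\sigma=\phi(\Delta_\sigma)$.

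Cut $\Delta_\sigma$ by a cubical grid of side $r/(4\sqrt n)$ having $u_\sigma$ as a main diagonal direction. The cells are the images of the resulting convex polytopes of dimension $n$. The bounds on diameter and overlap follow from the bi-Lipschitz estimate. The field $\phi^*\xi_\sigma$ is close to the constant field $u_\sigma$, so it is transverse to the facets of $\Delta_\sigma$ and to the hyperplanes of the grid. The boundaries of the cells are thus negligible by lemma \ref{lem:measure}(iii).
\end{proof}

Write $\pm$ for the sign of a simplex. The following quantity plays the part of the degree.

\begin{lem}\label{lem:degree}
There is a constant $\nu>0$, independent of $\epsilon$, such that for every $w\in X$,
\[
\sum_\sigma\pm\, m_w(X_\sigma)=\nu .
\]
\end{lem}

\begin{proof}
Call the left side $\nu(w)$. It is continuous, because each $\partial X_\sigma$ is negligible. For a compactly supported form $\omega$ on $X$, let $\bar\omega=\int_Hh_*\omega\,d\mu(h)$, which is $H$-invariant. If $\omega$ has degree $n$, Fubini's theorem gives
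\begin{equation}\label{eq:average}
\int_M\D^*\bar\omega=\sum_\sigma\pm\int_{X_\sigma}\bar\omega=\int_X\nu(w)\,\omega .
\end{equation}
If $\omega$ is smooth and $\int_X\omega=0$, then $\omega=d\eta$ with $\eta$ compactly supported. So $\bar\omega=d\bar\eta$, and the left side of \eqref{eq:average} vanishes. Hence $\nu(w)$ is constant.

Choose a compactly supported continuous function $\psi_0\geq0$ with $\bar\psi_0\geq1$ on $Z$, and put $\psi=\psi_0/\max(1,\bar\psi_0)$. Then $\bar\psi=1$ on $Z$. Taking $\omega=\psi\vol_X$ in \eqref{eq:average} gives $\Vol(\rho)=\nu\int_X\psi\vol_X$. So $\nu$ is positive and independent of $\epsilon$.
\end{proof}

\subsection{Packing the negative simplices}

By lemma \ref{lem:measure}(ii) we can fix $\epsilon$ so small that
\begin{equation}\label{eq:small}
C_n\, m_w\bigl(\bar B(w,9\epsilon)\bigr)<\nu/2\qquad\text{for all }w\in Z.
\end{equation}

\begin{prop}\label{prop:packing}
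The negative simplices can be cut into cells $Q_1,\dots,Q_k$ for which there are pairwise disjoint balls $Q_1',\dots,Q_k'\subset M$ with the following property. Each $Q_i'$ lies in the interior of a positive simplex, and suitable lifts of $Q_i$ and $Q_i'$ have the same developed image.
\end{prop}

\begin{proof}
Identify each simplex $\sigma$ with $X_\sigma$. For each cell $Q$ we must find a \emph{copy} $\gamma Q$, with $\gamma\in\Gamma$, in the interior of some positive $X_\tau$. Copies in the same $X_\tau$ must be disjoint.

We treat the negative simplices one at a time. Let $\sigma$ be the next. For positive $\tau$, let $\Omega_\tau$ be the interior of $X_\tau$ with the copies placed so far removed. The measures $m_w$ are $\Gamma$-invariant and all boundaries are negligible. So the copies have the same total measure as the negative simplices already treated, and lemma \ref{lem:degree} gives
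\[
\sum_\tau m_w(\Omega_\tau)\geq\nu\qquad\text{for all }w.
\]
Let $\Omega_\tau^r$ be the open set of points whose closed $r$-ball lies in $\Omega_\tau$. As $r\to0$ these sets increase to $\Omega_\tau$. By lower semicontinuity and compactness there is $r<\epsilon$ with
\begin{equation}\label{eq:room}
\sum_\tau m_w(\Omega_\tau^r)>\nu/2\qquad\text{for all }w\in X_\sigma .
\end{equation}

Cut $X_\sigma$ into cells as in lemma \ref{lem:jiggle}, for this $r$, and place their copies in turn. Let $Q$ be the next cell, and pick $w\in Q$. Consider the closed $r$-neighbourhoods of the copies of the earlier cells of $X_\sigma$. By invariance and the bound on overlap, the sum of their $m_w$-measures is at most $C_n\,m_w(\bar B(w,9\epsilon))$. By \eqref{eq:small} this is less than $\nu/2$.

Comparing with \eqref{eq:room}, we find $\tau$ and $h\in H$ such that $hw$ lies in $\Omega^r_\tau$, at distance more than $r$ from those of these copies which were placed in $X_\tau$. This is an open condition on $h$, so it is satisfied by some $\gamma\in\Gamma$. As $\gamma Q$ lies within $r/2$ of $\gamma w$, it is the required copy.
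\end{proof}

\section{The construction of branched structures}\label{sec:construction}

\subsection{The non-discrete case}

\begin{proof}[Proof of theorem \ref{thm:main}]
We have seen that (i) implies (ii). Assume (ii), and take the folded structure and the balls $Q_i,Q_i'$ of proposition \ref{prop:packing}.

Cancel $Q_1$ with $Q_1'$, then $Q_2$ with $Q_2'$, and so on. The $Q_i$ have disjoint interiors, and the $Q_i'$ are disjoint from each other and from all the $Q_j$. So each pair survives as a pair of disjoint embedded balls until its turn comes. We obtain manifolds
\[
M=M_0,\quad M_1,\quad\dots,\quad M_k,\qquad M_i\cong M_{i-1}\#(S^1\times S^{n-1}).
\]
They carry representations $\rho_i$, each extending the previous one and having image $\Gamma$.

The last manifold $M_k$ is made of what remains of the positive simplices, glued along tame sets. Its equivariant map is therefore a branched structure with holonomy $\rho_k$. Every $\rho_i$ has positive volume and infinite degree. Applying corollary \ref{cor:handles} $k$ times shows that $\rho$ is the holonomy of a branched structure on $M$.
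\end{proof}

\subsection{The discrete case in dimension three}

Now let $n=3$, let $\Gamma$ be discrete, and suppose $d=\deg\rho\geq3$. We first show that the problem depends only on the bordism class. The handle trading in the proof is standard; compare \cite{CGO}.

\begin{lem}\label{lem:bordism}
Let $(M_0,\rho_0)$ be bordant to $(M,\rho)$ over $\Gamma$, where $M_0$ is connected and $\rho_0$ has image $\Gamma$. If $\rho_0$ is the holonomy of a branched structure, then so is $\rho$.
\end{lem}

\begin{proof}
Build the cobordism $W$ on $M_0$ with handles of index $1$, $2$ and $3$. Since $\rho_0$ is onto, for each $1$-handle there is a loop with trivial holonomy which passes once over it and over no other. Surgery on this loop in the interior of $W$ replaces the $1$-handle by a $2$-handle, and retains the homomorphism to $\Gamma$. Working from the other end, we remove the $3$-handles likewise.

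So $(M,\rho)$ is obtained from $(M_0,\rho_0)$ by successive surgeries on framed loops with trivial holonomy. Apply proposition \ref{prop:surgery} to each.
\end{proof}

\begin{lem}\label{lem:model}
There is a pair $(M_0,\rho_0)$ as in lemma \ref{lem:bordism} such that $\rho_0$ is the holonomy of a branched structure.
\end{lem}

\begin{proof}
The quotient $O=X/\Gamma$ is a closed orientable $3$-orbifold. Its singular set $\Sigma$ is a disjoint union of circles and a trivalent graph, and may be empty. As $\Gamma$ acts freely on $\hat M$, we can choose a smooth equivariant map $f$ transverse to the lifts of the vertices, edges and circles of $\Sigma$. Recall that cancelling changes $(M,\rho)$ by a bordism.

\medskip\noindent
\textbf{Step 1: near the singular set.} Over a lift of a vertex, the preimages in $\hat M$ have signed count $d>0$. By cancelling small balls we remove all the negative ones.

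Let $e$ be an open edge or a circle of $\Sigma$, with isotropy of order $m$, and orient it. Its preimage in $M$ is a $1$-manifold. We orient this so that it runs forwards along $e$ where $f$ preserves orientation, and backwards where $f$ reverses orientation. Its total degree over $e$ is $d/m>0$. Each non-closed component has degree $1$, since all preimages of vertices are now positive.

Suppose a closed component has degree at most $0$. After a small perturbation it runs backwards over some regular value. A component of positive degree runs forwards over the same value. Cancelling small balls about the two points, and rounding corners, joins these components into one. After finitely many such steps every component has positive degree.

Now change only the coordinate of $f$ along $e$, inside a thin tube about each component, so that every component runs forwards throughout. Then $f$ is an orientation-preserving local homeomorphism at each point over $\Sigma$. So there is a tame regular neighbourhood $U$ of $\Sigma$ such that $f$ is a $d$-fold covering over the preimage of $U$ in $X$.

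\medskip\noindent
\textbf{Step 2: away from the singular set.} Let $O_1$ be the closure of $O\setminus U$, a compact connected $3$-manifold, and let $M_1\subset M$ be its preimage. The map $M_1\To O_1$ has degree $d$ and is a covering on the boundary. We construct a branched covering $M_1'\To O_1$ of degree $d$ with the same boundary.

Over a collar of $\partial O_1$ use the product of the boundary covering with an interval. Triangulate the rest of $O_1$ and take $d$ copies of each tetrahedron. Over each triangle, match the $d$ sheets on one side with the $d$ sheets on the other in any way. Resolving, as in section \ref{sec:local}, turns the result into a manifold. Finally, over a small evenly covered ball, insert an unlink of $d-1$ branch circles with monodromies $(1\,2),(2\,3),\dots,(d-1\;d)$. The preimage of that ball becomes connected.

Let $M_0$ be $M$ with $M_1$ replaced by $M_1'$. It has a $\Gamma$-cover which is an equivariant $d$-fold branched covering of $X$. This cover is connected, because the preimage of a ball is. So $M_0$ is connected and has a branched structure whose holonomy $\rho_0$ is onto $\Gamma$.

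The closed manifold $M_1\cup(-M_1')$ represents zero in $H_3(O_1)$. Indeed this group vanishes if $\Sigma\neq\emptyset$, and otherwise the two degrees cancel. In dimension three, oriented bordism coincides with integral homology, so the manifold bounds over $O_1$. Adjoining the product of $M\setminus M_1$ with an interval gives a bordism over $\Gamma$ from $(M,\rho)$ to $(M_0,\rho_0)$. It can be taken connected, by discarding closed components, since both ends have non-zero volume.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:three}]
If $\Gamma$ is not discrete, apply theorem \ref{thm:main}. If it is discrete and $\deg\rho\geq3$, apply lemmas \ref{lem:bordism} and \ref{lem:model}. In either case, resolving makes the branch set a link of index $2$.
\end{proof}

\section{Exceptions and non-uniqueness}\label{sec:exceptions}

We show that both exceptions in theorem \ref{thm:three} are needed. The first example also shows, in every dimension, that non-discreteness cannot be dropped from theorem \ref{thm:main}. Let $N=\hyp^n/\Gamma$ be a closed oriented hyperbolic manifold.

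\medskip\noindent
\textbf{Degree one.} Let $M=N\#T^n$, and let $\rho$ be induced by collapsing the torus. The developing map $\hat M\To\hyp^n$ of a branched structure would be a branched covering of degree $1$, hence a homeomorphism. Then $\hat M$ would be simply connected and $\rho$ would be faithful, which it is not.

\medskip\noindent
\textbf{Degree two.} Let $n=3$ and $M=N\#N\#T^3$. Let $\rho$ be induced by the degree $2$ map to $N$ which collapses the torus. We adapt Fox's observation \cite{Fox} that $T^3$ is not a double branched cover of $S^3$.

A branched structure would give a double branched covering $p:M\To N$ in the same homotopy class. Its covering involution preserves orientation, and the invariant part of $H^2(M;\Q)$ is $p^*H^2(N;\Q)$. So the involution acts by $-1$ on the subspace $V\subset H^1(M;\Q)$ orthogonal to $p^*H^2(N;\Q)$, and all triple cup products in $V$ vanish. But $V$ contains $H^1(T^3;\Q)$, a contradiction.

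\medskip
Finally, a representation is far from determining its structure. Whenever the branch set is non-empty, it can be pushed about as in lemma \ref{lem:clean} without changing the holonomy. One cannot in general use this freedom to straighten the link of theorem \ref{thm:three}. A hyperbolic cone-manifold with angle $4\pi$ along a smooth geodesic link is locally $\mathrm{CAT}(-1)$, hence aspherical, whereas the theorem applies to connected sums.

\end{document}
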